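\documentclass[11pt, oneside]{amsart}
\usepackage[text={5.58in,8.5in},centering,letterpaper]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{A topological non-embedding into $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the locally flat version of a question of Budney and Burton. There are closed 3-manifolds that embed smoothly in a homology 4-sphere and in $S^2\times S^2$, but have no locally flat embedding in $S^4$, even after a ball is removed.
\end{abstract}
\maketitle

Budney and Burton \cite[Question 8.3]{BB} ask whether a 3-manifold can embed in a homology 4-sphere without embedding in $S^4$. The difficulty is that the classical obstructions \cite{Han,Ep,GL,Kaw} see only the homology of the ambient manifold. McDonald found examples in the smooth category \cite{M1}, using instantons and building on \cite{Don,Tau}. He then moved them into $S^2\times S^2$ by surgering a loop that misses the 3-manifold \cite{M2}. His examples are homology 3-spheres, so they embed locally flatly in $S^4$ \cite{Fr}. They are also double branched covers of knots, so once punctured they embed smoothly in $S^4$ \cite{Ze}. To our knowledge the question has remained open for locally flat embeddings, the setting of \cite{Hil}, and for punctured 3-manifolds in either category. We settle both cases. Write $Y^\circ$ for $Y$ with an open ball removed.

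\medskip
\noindent{\bf Theorem.} {\it Let $G=\langle x_1,\dots,x_n\mid R_1,\dots,R_n\rangle$ be a perfect group, with $n\ge2$. There are infinitely many closed connected oriented 3-manifolds $Y$, each with a surjection $\pi_1(Y)\to G$, such that:
\begin{enumerate}
\item[(a)] $Y$ embeds smoothly in an integer homology 4-sphere, and if $n=2$ it also embeds smoothly in $S^2\times S^2$;
\item[(b)] if $Y^\circ$ embeds locally flatly in a topological integer homology 4-sphere $\Sigma$, then for every $\alpha\colon G\to\SU$ the composite $\pi_1(Y^\circ)\to G\to\SU$ extends to $\pi_1(\Sigma)$.
\end{enumerate}}
\medskip

Take $G=\langle x_1,x_2\mid x_1^5=x_2^3=(x_1x_2)^2\rangle$, the binary icosahedral subgroup of $\SU$. Then (b) forces $\pi_1(\Sigma)\neq1$, which gives the examples in the abstract. If $G$ is a free product of $m$ copies of this group, then $\Hom(G,\SU)$ has dimension $3m$, so $\pi_1(\Sigma)$ needs at least $m$ generators. Hence no single homology 4-sphere contains every 3-manifold that embeds in some homology 4-sphere. Our examples have $b_1=2n$, so we do not answer the question in \cite{K3} of whether every punctured homology 3-sphere embeds smoothly in $S^4$.

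We take two ideas from McDonald. The construction uses a cross section of a doubled 2-handlebody whose fundamental group surjects onto both sides, and surgers the double away from it, as in \cite{M2}. The obstruction is a representation that must extend over both sides of any embedding, as in \cite{M1}. What has to be replaced is the gauge theory. We use $L^2$-signatures, in the manner of \cite{COT1,COT2,Har}, to determine the nilpotent quotients of the complement. We then show that these quotients already force $\SU$ representations to exist.

\medskip
{\bf Part 1: The cross sections.}
Build a 4-dimensional handlebody from the presentation of $G$, with dotted circles $d_i$ and 0-framed 2-handles $h_j$. It is acyclic, so its double $X$ is a homology 4-sphere. A diagram of $X$ is obtained by adding a 0-framed meridian $m_j$ to each $h_j$, together with $n$ 3-handles and a 4-handle \cite{GS}.

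Let $A\subset X$ be the union of the 0-handle, the 1-handles and the handles $m_j$, and let $B$ be the closure of its complement. Their common boundary is $Y_0=\#^{2n}S^1\times S^2$. Its fundamental group $F$ is free on
\[
\mathcal B=\{x_1,\dots,x_n,y_1,\dots,y_n\},
\]
where $x_i$ is a meridian of $d_i$ and $y_j$ is a meridian of $m_j$. The curve $h_j$ represents $r_j=R_jy_j$. Thus $F/\nc{y_1,\dots,y_n}$ and $F/\nc{r_1,\dots,r_n}$ are both free on the $x_i$, and killing both families gives $G$. Parallel copies of the $y_i$ bound disjoint cocore discs in $A$, and parallel copies of the $r_j$ bound disjoint core discs in $B$.

Let $\mathcal C$ be the set of commutators $[y_i,gr_jg^{-1}]$ with $1\le i,j\le n$ and $g\in\mathcal B\cup\{1\}$. Let $\eta_1,\dots,\eta_L$ list the following \emph{test words}, for all $c\in\mathcal C$ and $g\in\mathcal B$:
\begin{equation}\label{tests}
c,\qquad (gcg^{-1})\,c^{-1},\qquad (x_1cx_1^{-1})(y_1cy_1^{-1})\,c^{-2}.
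\end{equation}
We represent them, up to conjugacy, by a link in $Y_0$ that bounds disjoint discs in $A$ and also bounds disjoint discs in $B$.

For each occurrence of a commutator $[y_i,gr_jg^{-1}]$, take new parallel copies of $y_i$ and $r_j$, with the annuli given by their disc framings. Push a finger of the second annulus along a path representing $g$, and plumb it to the first. This gives a punctured torus whose boundary represents the commutator, and these tori can be made disjoint. Pushing them into $A$ and compressing along the copies of $y_i$ gives disjoint discs in $A$. Compressing along the copies of $r_j$ gives disjoint discs in $B$. Band sums of the boundary curves now realize all the words \eqref{tests}. We denote the resulting curves by $\eta_l$ as well.

Fix an integer $N\ge4n$, and let $J_l$ be the connected sum of $2^lN$ right-handed trefoils. Define $Y$ by replacing a tubular neighborhood of each $\eta_l$ with the exterior $E(J_l)$. We glue the meridian of $J_l$ to the null-homologous longitude of $\eta_l$, and the longitude of $J_l$ to the meridian of $\eta_l$.

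Abelianizing each $\pi_1(E(J_l))$ gives a surjection $q\colon\pi_1(Y)\to F$, and hence a surjection onto $G$. A nilpotent quotient of a knot group is cyclic. Therefore
\begin{equation}\label{factor}
\text{every homomorphism from $\pi_1(Y)$ to a nilpotent group factors through $q$.}
\end{equation}
In particular $H_1(Y)=H_1(F)=\Z^{2n}$.

\medskip
{\bf Part 2: $Y$ embeds in $X$ and in $S^2\times S^2$.}
The two discs bounded by $\eta_l$ form a sphere $S_l\subset X$, and these spheres are disjoint. Each has a neighborhood $S^2\times D^2$ meeting $Y_0$ in $(\text{equator})\times D^2$. The product framing of $\eta_l$ is the null-homologous one, because $A$ has zero intersection form.

Now consider a knot $J\subset S^3\subset S^4$. Its Seifert framing, together with the normal to $S^3$, frames it as a circle in $S^4$. This framing extends over a Seifert surface, so the framed circle is isotopic in $S^4$ to the one given by the unknot. Its exterior in $S^4$ is therefore $S^2\times D^2$. This exterior contains $E(J)$, properly embedded with the same parametrized boundary as $(\text{equator})\times D^2$. Making this replacement near each $S_l$ embeds $Y$ smoothly in $X$.

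Suppose $n=2$. The core circle of the 1-handle $d_1$ misses $Y_0$, and by general position it misses the $S_l$. So $Y$ survives surgery on this circle, which changes the dot on $d_1$ to a 0. The result is $S^2\times S^2$ by the argument of \cite{M2}, which we recall.

Slides over the $m_j$ split $d_1$ off as a 0-framed unknot, which cancels a 3-handle. What remains is the double of a handlebody with one 1-handle and two evenly framed 2-handles. These represent $x_2^{a}$ and $x_2^{b}$, with $a,b$ coprime since $G$ is perfect. Such a double depends only on the homotopy classes of the attaching circles and the parities of their framings \cite{GS}. Handle slides following the Euclidean algorithm reduce $(a,b)$ to $(1,0)$ and keep the framings even. After a cancellation we have the double of $S^2\times D^2$. This proves (a).

\medskip
{\bf Part 3: Extending representations.}
Let $\gamma_k\Gamma$ denote the lower central series of a group $\Gamma$, and put $\gamma_\omega\Gamma=\bigcap_k\gamma_k\Gamma$. The next statement replaces the instanton argument. It is modeled on the degree argument of Gerstenhaber and Rothaus \cite{GR}; see \cite{How} for an earlier use of conjugation symmetry in such arguments.

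\medskip
\noindent{\bf Proposition.} {\it Let $\Gamma$ be finitely presented, and let $a_1,\dots,a_m\in\Gamma$. Suppose the map to $\Gamma$ from the free group on the $a_i$ induces an isomorphism modulo $\gamma_k$ for every $k$. Then for any $u_1,\dots,u_m\in\SU$ there is a representation $\beta\colon\Gamma\to\SU$ with $\beta(a_i)=u_i$ and $\beta(\gamma_\omega\Gamma)=1$.}
\medskip

\noindent\emph{Proof.}
A finite presentation makes $\mathcal R=\Hom(\Gamma,\SU)$ the set of real points of an affine scheme over $\R$. Let $\theta$ be the trivial representation, and let $p\colon\mathcal R\to\SU^m$ be evaluation on the $a_i$.

We first study $\theta$ using Artin rings, as in \cite{GM}. A deformation of $\theta$ over a local Artin $\R$-algebra takes values in the group of unit quaternions congruent to $1$ modulo the maximal ideal. This group is nilpotent. So every such deformation kills $\gamma_\omega\Gamma$, and by hypothesis the values on the $a_i$ determine it and can be chosen freely. Thus $p$ induces an isomorphism of completed local rings at $\theta$. It follows that $\theta$ is a smooth point and that $p$ is a local diffeomorphism there. It also follows that for each $w\in\gamma_\omega\Gamma$ the regular function $\beta\mapsto\beta(w)-1$ vanishes near $\theta$, and hence on the irreducible component of $\mathcal R$ through $\theta$.

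Let $Z$ be this component. It is a compact real algebraic set of dimension $3m$, invariant under conjugation, and all its points kill $\gamma_\omega\Gamma$. In any semialgebraic triangulation of $Z$, the sum of the $3m$-simplices is a cycle modulo 2 \cite[Chapter 11]{BCR}. Call its class $[Z]$. It suffices to show that $p_*[Z]\ne0$ in $H_{3m}(\SU^m;\Z/2)$, since then $p|_Z$ is onto.

We compute this degree over the identity. The fiber of $p|_Z$ there is $\{\theta\}\sqcup K$ with $K$ compact, and $\theta$ contributes $1$. Let $\iota$ be the involution given by conjugation by $\operatorname{diag}(i,-i)$. A representation fixed by $\iota$ is diagonal, so it factors through $H_1(\Gamma)$, which is generated by the $a_i$. Hence $\iota$ acts freely on $K$.

Choose an invariant open neighborhood $U\subset Z\setminus\{\theta\}$ of $K$ on which $\iota$ is free, and which $p$ maps into an exponential chart in $V=\mathfrak{su}(2)^m$. The contribution of $K$ is $\langle p^*\tau,[Z]\rangle$, where $\tau$ generates $H^{3m}(V,V\setminus0;\Z/2)$ and $p^*\tau\in H^{3m}(U,U\setminus K;\Z/2)$. Since $p$ is equivariant, it defines a section of the vector bundle $(U\times V)/\iota\to U/\iota$. Pulling back the Thom class by this section shows that $p^*\tau$ comes from the quotient pair.

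Triangulate $Z/\iota$ finely, with the image of the fixed set as a subcomplex, and lift the triangulation to $Z$. Near $K$ the simplices of $[Z]$ come in pairs exchanged by $\iota$, so they project to zero modulo 2. Thus $K$ contributes $0$, and the degree is $1$. \qed

\medskip
{\bf Part 4: The complement has free nilpotent quotients.}
From now on, suppose $Y^\circ$ is locally flatly embedded in a homology 4-sphere $\Sigma$. After shrinking $Y^\circ$ slightly, we may thicken it to $Y^\circ\times[-1,1]$ with locally flat boundary. The closure $W$ of the complement is a compact connected topological 4-manifold with boundary $Y\#{-Y}$.

Put $\Gamma=\pi_1(W)$, with base point on the connected sum sphere. The two copies of $Y^\circ$ give homomorphisms $f_\pm\colon\pi_1(Y)\to\Gamma$. By van Kampen's theorem,
\begin{equation}\label{vk}
\pi_1(\Sigma)=\Gamma/\nc{f_+(g)f_-(g)^{-1}:g\in\pi_1(Y)}.
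\end{equation}
Mayer--Vietoris gives $H_j(\partial W)\cong H_j(Y^\circ)\oplus H_j(W)$ for $j=1,2$. So $b_2(W)=2n$, and $H_2(\partial W)\to H_2(W)$ is onto. Writing $g_\pm\in H_1(W)$ for the images of $g\in H_1(Y)$, we also find that
\begin{equation}\label{iso}
g\longmapsto g_+-g_-\quad\text{is an isomorphism }H_1(Y)\to H_1(W).
\end{equation}

By \eqref{factor}, the map $\pi_1(\partial W)\to\Gamma/\gamma_k\Gamma$ factors through the free group $F*F$. It is therefore zero on $H_2$. Since $H_2(\partial W)$ surjects onto $H_2(\Gamma)$, the first map in Stallings' exact sequence \cite{St}
\[
H_2(\Gamma)\to H_2(\Gamma/\gamma_k\Gamma)\to\gamma_k\Gamma/\gamma_{k+1}\Gamma\to0\qquad(k\ge2)
\]
vanishes. The same is true for a free group. Induction on $k$ and the five lemma now show, as in \cite{Dw}, that
\begin{equation}\label{free}
\text{any elements of $\Gamma$ forming a basis of $H_1(\Gamma)$ satisfy the Proposition's hypothesis.}
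\end{equation}

Let $\mathfrak A$ be the ring of power series over $\Q$ in noncommuting variables $X_1,\dots,X_{2n}$, with maximal ideal $\mathfrak m$. The Magnus expansion sends the generators of a free group to the $\exp X_i$, and its kernel modulo $\mathfrak m^k$ is $\gamma_k$. So \eqref{free} gives a homomorphism $e\colon\Gamma\to1+\mathfrak m$ with kernel $\gamma_\omega\Gamma$. Each $\log e(w)$ is a Lie series. Its linear term is the class of $w$ in $H_1(\Gamma;\Q)$, which we identify with the span of the $X_i$. By \eqref{factor}, the maps $e\circ f_\pm$ descend to homomorphisms $e_\pm\colon F\to1+\mathfrak m$.

\medskip
{\bf Part 5: Signatures compare the two sides.}
Let $\rho(M,\varphi)$ be the von Neumann $\rho$-invariant of a closed oriented 3-manifold $M$ and a homomorphism $\varphi\colon\pi_1(M)\to\Lambda$. We only consider torsion-free nilpotent groups $\Lambda$, and we use two facts.
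\begin{enumerate}
\item[(i)] If $M$ bounds a compact oriented topological 4-manifold $V$ over which $\varphi$ extends, then $\rho(M,\varphi)=\sigma^{(2)}(V,\varphi)-\sigma(V)$ \cite[\S5]{COT1}. Moreover $|\sigma^{(2)}(V,\varphi)|\le b_2(V)$ \cite[\S2]{Cha}.
\item[(ii)] Let $M_J$ be 0-surgery on a knot $J$, and let $\varphi$ have cyclic image. Then $\rho(M_J,\varphi)$ is zero if $\varphi$ is trivial. Otherwise it is the average of the Levine--Tristram signature function of $J$ \cite[\S5]{COT2}. This average is additive, and equals $-4/3$ for the right-handed trefoil.
\end{enumerate}
By (i), every $\rho$-invariant of $Y_0=\partial(\natural^{2n}S^1\times B^3)$ vanishes. For $\varphi\colon F\to\Lambda$, the infection formula \cite[Lemma 2.3]{CHL} then gives
\begin{equation}\label{rho}
\rho(Y,\varphi\circ q)=-\frac{4N}{3}\sum_{l\,:\,\varphi(\eta_l)\ne1}2^l .
\end{equation}

We recall why the formula applies here. Glue each $M_{J_l}\times I$ to $Y_0\times I$ by identifying the surgery solid torus with a neighborhood of $\eta_l$. This gives a cobordism from $Y_0\sqcup\bigsqcup_lM_{J_l}$ to $Y$ over which $\varphi$ extends. If $\varphi(\eta_l)\ne1$, the solid torus has no $L^2$-homology. For ordinary coefficients, or if $\varphi(\eta_l)=1$, its first homology injects into that of $M_{J_l}$. By Mayer--Vietoris all second homology comes from the boundary, so both signatures vanish.

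The test word $[y_1,r_2]$ is nontrivial in $F$, so it survives in a torsion-free nilpotent quotient. By \eqref{factor} and \eqref{rho}, the largest value of $|\rho(Y,\cdot)|$ over these quotients is finite and at least $4N/3$. Varying $N$ therefore gives infinitely many distinct manifolds $Y$.

Now let $\psi\colon\Gamma\to\Lambda$ be any homomorphism. Attach a 3-handle to $W$ along the connected sum sphere and apply (i), to get
\[
|\rho(Y,\psi f_+)-\rho(Y,\psi f_-)|\le 2b_2(W)=4n<4N/3.
\]
Distinct sets of indices give distinct integer sums in \eqref{rho}. Hence $\psi f_+$ and $\psi f_-$ kill exactly the same test words.

If $\mathfrak J\subset\mathfrak m$ is a two-sided ideal, the image of $1+\mathfrak m$ in $\mathfrak A/(\mathfrak J+\mathfrak m^k)$ is a torsion-free nilpotent group. Taking $\psi$ to be $e$ followed by this projection, for all $\mathfrak J$ and $k$, we conclude that
\begin{equation}\label{ideal}
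e_+(\eta_l)-1\text{ and }e_-(\eta_l)-1\text{ generate the same closed two-sided ideal of }\mathfrak A.
\end{equation}

\medskip
{\bf Part 6: Both sides kill the commutators.}
We claim that $e_+(c)=e_-(c)=1$ for every $c\in\mathcal C$. If not, then by \eqref{ideal} the elements $C=e_+(c)-1$ and $C'=e_-(c)-1$ generate the same nonzero closed ideal $\mathfrak J$. We will use the other test words to contradict \eqref{iso}.

Let $\mathfrak S$ be the ring of power series over $\Q$ in $2n$ commuting variables. Write $a\mapsto\bar a$ for the abelianization $\mathfrak A\to\mathfrak S$, and $\epsilon(a)$ for the constant term of $a$. We first construct a continuous linear map $\delta\colon\mathfrak J\to\mathfrak S$ with
\begin{equation}\label{delta}
\delta(C)=1,\qquad\delta(aub)=\bar a\,\delta(u)\,\epsilon(b)\quad(a,b\in\mathfrak A,\ u\in\mathfrak J).
\end{equation}

The construction is an iterated Fox derivative. Let $s_0,\dots,s_k$ be disjoint sets of $2n$ commuting variables. Given a monomial of $\mathfrak A$, mark $k$ of its letters. Record the marked letters in order as a tensor, and abelianize the $k+1$ remaining segments in the variables $s_0,\dots,s_k$ respectively. Summing over all markings defines a continuous linear map
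\[
D_k\colon\mathfrak A\to\Q[[s_0,\dots,s_k]]\otimes(\Q^{2n})^{\otimes k}.
\]
These maps satisfy $D_k(ab)=\sum_{i+j=k}D_i(a)D_j(b)$, where the product is concatenation.

If $C$ has lowest degree $d$, then $D_d(C)\ne0$. Let $k$ be least with $D_k(C)\neq0$. Since $c$ is a commutator, $D_0(C)=\bar C=0$, so $k\ge1$. The maps $D_i$ with $i<k$ vanish on $\mathfrak J$, and therefore
\[
D_k(aub)=\bar a(s_0)\,D_k(u)\,\bar b(s_k)\qquad(u\in\mathfrak J).
\]
The target of $D_k$ is a free module over a power series ring, so multiplication by $D_k(C)$ embeds $\Q[[s_0,s_k]]$ in it as a closed subspace. Each $D_k(u)$ is thus a unique multiple of $D_k(C)$ by a series in $s_0$ and $s_k$. Setting $s_k=0$ in that series defines $\delta(u)$, and \eqref{delta} follows.

Equation \eqref{delta} has three consequences.
\begin{itemize}
\item The closed ideal generated by $u\in\mathfrak J$ maps onto the ideal $(\delta(u))$ of $\mathfrak S$. In particular $\delta(C')$ is a unit.
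\item The map $w\mapsto\delta(w-1)$ is a homomorphism from $1+\mathfrak J$ to the additive group of $\mathfrak S$, because $\bar u=0$ for $u\in\mathfrak J$.
\item Conjugating $w$ by $e_\pm(g)$ multiplies $\delta(w-1)$ by $\exp(g_\pm)$, where we view $g_\pm$ as a linear form in $\mathfrak S$.
\end{itemize}

Apply \eqref{ideal} to the second word in \eqref{tests}. For each $g\in\mathcal B$, the series $\exp(g_+)-1$ and $\exp(g_-)-1$ generate the same ideal of $\mathfrak S$. So $g_-=\lambda_gg_+$ for some nonzero $\lambda_g\in\Q$. By \eqref{iso}, the classes $(1-\lambda_g)g_+$ form a basis. Hence every $\lambda_g$ differs from $1$, and the $g_+$ are coordinates for $\mathfrak S$.

Put $u=(x_1)_+$, $v=(y_1)_+$, $\lambda=\lambda_{x_1}$ and $\mu=\lambda_{y_1}$. The third word in \eqref{tests} shows that
\[
\exp(u)+\exp(v)-2\qquad\text{and}\qquad\exp(\lambda u)+\exp(\mu v)-2
\]
generate the same ideal. The first vanishes exactly when $v=-u-u^2+\cdots$, and the second exactly when $\mu v=-\lambda u-\lambda^2u^2+\cdots$. Thus $\mu=\lambda=\lambda^2$, so $\lambda=1$. This contradiction proves the claim.

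\medskip
{\bf Part 7: The representation extends over $\Sigma$.}
Commuting homogeneous elements of a free Lie algebra over $\Q$ are proportional. By subtracting lowest terms, the same holds for commuting Lie series.

Fix a sign, and suppose that $e_\pm(y_i)\ne1$ and $e_\pm(r_j)\ne1$ for some $i$ and $j$. Put $\xi=\log e_\pm(r_j)$. By Part 6, both $\xi$ and its conjugate by $e_\pm(g)$ are nonzero multiples of $\log e_\pm(y_i)$, for every $g\in\mathcal B$. They have the same lowest term, so they are equal. Hence $\log e_\pm(g)\in\Q\xi$ for all $g\in\mathcal B$, and the classes $g_\pm$ span a subspace of dimension at most one.

So for each sign, one of three things happens: $e_\pm$ kills every $y_i$, or it kills every $r_j$, or the classes $g_\pm$ span at most a line. In the first two cases they span a subspace of dimension at most $n$. By \eqref{iso}, the two spans together have dimension $2n$. As $n\ge2$, the third case cannot occur. The two signs cannot kill the same family either, by \eqref{iso} applied to $y_1$ or $r_1$. After exchanging the signs if necessary, $e_+$ kills every $y_i$ and $e_-$ kills every $r_j$.

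Lift each $x_i$ to $\pi_1(Y)$, and put $a_i=f_+(x_i)$ and $b_i=f_-(x_i)$. The classes of the $a_i$ generate the image of $f_+$ in $H_1(\Gamma)\cong\Z^{2n}$, and those of the $b_i$ generate the image of $f_-$. By \eqref{iso} they together form a basis. Given $\alpha\colon G\to\SU$, the Proposition and \eqref{free} provide $\beta\colon\Gamma\to\SU$ with
\[
\beta(a_i)=\beta(b_i)=\alpha(x_i),\qquad\beta(\gamma_\omega\Gamma)=1.
\]
Since $\gamma_\omega\Gamma=\ker e$, the map $\beta f_+$ factors through $F/\nc{y_1,\dots,y_n}$, and $\beta f_-$ factors through $F/\nc{r_1,\dots,r_n}$. Both of these groups are generated by the $x_i$. So $\beta f_+$ and $\beta f_-$ both equal the composite $\pi_1(Y)\to G\to\SU$. By \eqref{vk}, $\beta$ descends to a representation of $\pi_1(\Sigma)$ extending this composite. This proves (b). \qed

\end{document}
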